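\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title{Projections and plane sections in families without linear obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in all dimensions and codimensions, the families $P_\lambda:\Rn\to\R^m$ for which Marstrand's projection theorem holds for self-similar sets: every fixed $m$-plane has to be mapped onto $\R^m$ for almost all $\lambda$. For real analytic families the same condition gives projections of positive measure and level sets of dimension $s-m$, when the dimension $s$ of the set exceeds $m$. It also characterizes the projection theorem for the packing dimension of sets with positive lower density, and for the Assouad dimension of arbitrary bounded sets. The proofs rest on a formula which expresses the dimensions of all projections of a statistically self-similar measure through countably many of them. We give an application to intersections.
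\end{abstract}

\maketitle

\section{Introduction}

Consider linear maps $P_\lambda:\Rn\to\R^m$, $1\le m<n$, whose parameter is distributed according to a measure $\omega$. For the family of all orthogonal projections the classical theorems, which go back to Marstrand \cite{M}, say that an $s$-dimensional set typically has a projection of dimension $\min\{s,m\}$. For $s>m$ they also say that the projection has positive measure and that the level sets have dimension $s-m$. Mattila showed in \cite{M2} that the last statement passes to any smaller family whose projected Frostman measures obey a uniform $L^2$ estimate, at least for measurable sets $A$ with
\begin{equation}\label{ld}
0<\mathcal H^s(A)<\infty,\qquad \liminf_{r\to0}r^{-s}\mathcal H^s(A\cap B(x,r))>0\ \text{ for $\mathcal H^s$ almost all }x\in A.
\end{equation}
He removed the density assumption in \cite{M3}. What remains is to decide which families satisfy these theorems. One condition is clearly needed:
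\begin{equation}\label{N}
\text{for every $m$-dimensional subspace $V$,}\quad P_\lambda(V)=\R^m\ \text{ for $\omega$ almost all }\lambda.
\end{equation}
The projection theorem is known for the osculating planes of a non-degenerate curve, by Gan, Guo and Wang \cite{GGW}, and Jeon and Oh \cite{JO} treat positive measure in that setting. For $1<m<n-1$ these families are very special. As Cohen, Shmerkin, Wang and Zakharov point out in \cite{CSWZ}, the problem is open even for polynomial curves.

In Section \ref{proj} we show that \eqref{N} is sufficient, with no regularity of the family or of $\omega$, in three situations: for the Hausdorff dimension of self-similar sets, for the Assouad dimension of arbitrary bounded sets, and for the packing dimension of sets satisfying \eqref{ld}. In the first two we prove more. There are countably many $m$-planes, depending on the set, such that \emph{every} linear map which is injective on all of them is good. Along an analytic curve satisfying \eqref{N} there are thus only countably many exceptions. All this comes from the formula in Theorem \ref{formula}.

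In Section \ref{levels} we turn to level sets. Theorem \ref{level} gives the conclusions of \cite[Theorem 3.1]{M2} for self-similar sets with the open set condition and real analytic families, with the $L^2$ hypothesis replaced by the necessary condition \eqref{N}. In Section \ref{inters} we deduce the formula $\dim A\cap(g_\lambda(B)+z)=s+t-n$ for two such sets in the full range $s+t>n$, for example along generic curves of linear maps $g_\lambda$.

These results fall short of a theorem for all Borel sets. Even under \eqref{ld} we obtain neither the Hausdorff dimension of the projections nor that of the level sets; see Remark \ref{short}.

The closest earlier work is that of Wu \cite{W}, who proved Theorem \ref{formula} and its consequences for projections from the plane onto lines, and of Orponen \cite{O} on planar Ahlfors regular sets. The idea of viewing a projection in a nearby direction as a convolution, and then applying Hochman's inverse theorem \cite{H}, is taken from that line of work. Our contribution to it is the choice of the subspaces $N$ and $F$ in Lemma \ref{gap}, which turns it into a description of all exceptions in all dimensions. We use Furstenberg's Markov chains of measures \cite{F} and the local entropy averages of Hochman and Shmerkin \cite{HS}. The passage from full dimension to absolute continuity by a gain at high frequencies is in the spirit of \cite{SS}, and the splitting of frequencies along a flag resembles that of \cite{GGW}. Restricted projections of self-similar measures were studied in \cite{AS}, and families of planes subject to a non-concentration condition in \cite{OS} and \cite{CSWZ}.

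\section{Preliminaries}

We write $\dim$, $\dim_P$ and $\dim_A$ for the Hausdorff, packing and Assouad dimensions, $\mathcal L^m$ for Lebesgue measure and $f_\sharp\mu$ for an image measure. For a linear subspace $W$, the orthogonal projection onto $W^\perp$ is $Q_W$. The distance of two subspaces of the same dimension is $\|Q_W-Q_{W'}\|$. The letter $C$ and the symbols $O(1)$, $\lesssim$ refer to constants independent of the scale parameters.

The dyadic cube of side $2^{-k}$ containing $y$ is $[y]_k$. Logarithms are to base 2, $H(\cdot\mid\cdot)$ is conditional Shannon entropy, and $H_k(\sigma)$ is the entropy of $[y]_k$ when $y$ has law $\sigma$. Such entropies change by $O(1)$ under a translation, a linear map of bounded distortion, a perturbation of size $O(2^{-k})$, or conditioning on a variable with boundedly many values. We use this without comment.

A \emph{component} of level $i$ of a probability measure $\sigma$ is its normalized restriction to a dyadic cube of side $2^{-i}$, magnified to the unit cube. A random component is chosen according to the mass of the cube. The only deep result we need is the following, see \cite[Theorem 2.8]{H}.

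\begin{thm}[Hochman]\label{hochman}
Given $R,\epsilon>0$ and $r\in\mathbb N$, there are $\delta>0$ and $l_0$ with the following property. Let $l\ge l_0$, and let $\sigma,\tau$ be probability measures on $[-R,R]^q$ with $H_l(\sigma*\tau)<H_l(\sigma)+\delta l$. Then there are subspaces $V_0,\dots,V_l$ such that, for $i$ uniform in $\{0,\dots,l\}$ and independent random components $\sigma',\tau'$ of level $i$, with probability at least $1-\epsilon$,
$$H_r(\sigma')\ge H_r(Q_{V_i\sharp}\sigma')+(\dim V_i-\epsilon)r-O(1)$$
and $\tau'$ gives mass at least $1-\epsilon$ to the $\epsilon$-neighbourhood of a translate of $V_i$.
\end{thm}

Call $\sigma'$ \emph{$(c,r)$-unsaturated} if $H_r(\sigma')\le H_r(Q_{e\sharp}\sigma')+(1-c)r$ for every line $e$.

\begin{lm}\label{growth}
Given $R,c>0$, there is $\epsilon>0$ such that for every large $r$ there are $\delta>0$ and $l_0$ as follows. If $l\ge l_0$, $H_l(\tau)\ge cl$, and the random component $\sigma'$ above is $(c,r)$-unsaturated with probability at least $1-\epsilon$, then $H_l(\sigma*\tau)\ge H_l(\sigma)+\delta l$.
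\end{lm}

\begin{proof}
Otherwise Theorem \ref{hochman} applies. If $\epsilon<c/2$ and $r$ is large, an unsaturated $\sigma'$ can satisfy its conclusion only when $V_i=\{0\}$. So with probability at least $1-2\epsilon$ the measure $\tau'$ has mass $1-\epsilon$ in a ball of radius $\epsilon$. For $p=\lfloor\log(1/\epsilon)\rfloor$ this gives $\Ex H_p(\tau')\le C+3\epsilon qp$. By the chain rule $H_l(\tau)/l=\Ex H_p(\tau')/p+O(p/l)$, which is less than $c$ for small $\epsilon$ and large $l$.
\end{proof}

We describe statistical self-similarity as follows. A \emph{model} consists of an invertible measure preserving map $T$ of a standard probability space, increasing $\sigma$-algebras $\F_k=T^{-k}\F_0$ which generate all events, and a bounded random vector $X$ in $\Rn$ such that $2X-X\circ T$ is $\F_1$-measurable. Then
$$X=X_k+2^{-k}X\circ T^k,\qquad X_k\ \text{being $\F_k$-measurable}.$$
Let $\nu$ be the conditional law of $X$ given $\F_0$. Invariant events belong to $\F_0$ modulo null sets. Hence almost every ergodic component is again a model, with the same $\nu$.

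Set $e_k(W)=H([Q_WX]_k\mid\F_0)$. By stationarity,
\begin{equation}\label{stat}
H([Q_WX]_{j+k}\mid\F_j)=e_k(W)+O(1).
\end{equation}
Conditioning on $\F_j$ decreases entropy, so $e_{j+k+l}-e_{j+k}\ge e_{k+l}-e_k-C$. The case $k=0$ shows that
$$E(W)=\lim_{k\to\infty}e_k(W)/k$$
exists, and averaging over $j$ yields
\begin{equation}\label{incr}
e_{k+l}(W)-e_k(W)\le lE(W)+C\qquad\text{for all }k,l\ge0.
\end{equation}
In particular $E(W)\ge(e_l(W)-C)/l$. Moving $W$ by $2^{-l}$ changes $e_l(W)$ by $O(1)$, so $E$ is lower semicontinuous. Clearly $E(\Rn)=0$ and
\begin{equation}\label{mono}
E(W')\le E(W)\le E(W')+\dim W'-\dim W\qquad\text{for }W\subset W'.
\end{equation}

\begin{lm}\label{mass}
Let the model be ergodic, let $\mathcal K$ be a compact set of subspaces of the same dimension, and let $a<\min_{\mathcal K}E$. There are a neighbourhood $\mathcal U$ of $\mathcal K$ and events $G_{k,l}=T^{-k}G_{0,l}\in\F_{k+l}$ such that
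\begin{equation}\label{ball}
\Prob\big(G_{k,l}\cap\{|Q_WX-y|\le2^{-k-l}\}\mid\F_k\big)\le2^{-al}\qquad\text{for }W\in\mathcal U,\ y\in\Rn.
\end{equation}
Moreover, for each $\kappa>0$ the probability of $\bigcap_{k\ge0,\ l\ge l_0+\kappa k}G_{k,l}$ tends to 1 as $l_0\to\infty$.
\end{lm}

\begin{proof}
By compactness it is enough to treat $\mathcal K=\{W_0\}$, and by stationarity it is enough to prove \eqref{ball} for $k=0$. We may assume $a>0$. Fix a large $p$, and let $\mathcal U$ be the $2^{-p}$-neighbourhood of $W_0$. Let $2^{-\varphi}$ be the conditional probability, given $\F_0$, of the value taken by $[Q_{W_0}X_p]_p$. Then $\varphi$ is $\F_p$-measurable and $\Ex\varphi\ge e_p(W_0)-C$.

Let $W\in\mathcal U$ and $S=\{|Q_WX-y|\le2^{-l}\}$. For $0\le j\le l-p$, the event $S$ forces $[Q_{W_0}X_p\circ T^j]_p$ into an $\F_j$-measurable family of at most $C_1$ cubes, where $C_1$ does not depend on $p$. The conditional expectation of $2^{\varphi\circ T^j}$ on this family, given $\F_j$, is at most $C_1$. We apply this successively to the indices $j$ in one residue class modulo $p$, and then use H\"older's inequality over the $p$ classes. This gives
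$$\Ex\big(\chi_S\,2^{\Sigma_l/p}\mid\F_0\big)\le C_1^{l/p},\qquad \Sigma_l=\sum_{j=0}^{l-p}\varphi\circ T^j.$$
So \eqref{ball} holds with $G_{0,l}=\{\Sigma_l\ge(ap+\log C_1)l\}$. If $p$ is large, then $\Ex\varphi>ap+\log C_1$, and the last claim follows from Birkhoff's theorem.
\end{proof}

We record a consequence. Let $\xi$ be a variable which, given $\F_k$, takes at most $C$ values, and let $\sigma$ be the conditional law of $X$ given $\F_0$ and $\xi$. Then, for $\mathcal K$ and $a$ as in the lemma,
\begin{equation}\label{conc}
\Prob\big(H_{k+l}(Q_{W\sharp}\sigma)\ge al\ \text{ for all }W\in\mathcal K\big)\to1\qquad\text{as }l\to\infty,
\end{equation}
uniformly in $k$ and $\xi$. Indeed, use the lemma with some $a'>a$, and remove from $G_{k,l}$ the values of $\xi$ whose conditional probability given $\F_k$ is less than $1/l$. The remaining event has probability tending to 1. On it \eqref{ball} holds with the bound $l2^{-a'l}$, conditionally on $\F_k$ and $\xi$, and hence also conditionally on $\F_0$ and $\xi$.

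A probability measure $\mu$ is \emph{self-similar} if $\mu=\sum p_if_{i\sharp}\mu$ for finitely many contracting similarities $f_i(x)=r_iO_ix+b_i$ and weights $p_i>0$. No separation is assumed. We say that $\mu$ is \emph{of self-similar type} if it is self-similar or a product of two self-similar measures. Its \emph{dimension} is $\lim H_k(\mu)/k$. If a self-similar set $A$ of dimension $s$ satisfies the open set condition, then the normalized restriction of $\mathcal H^s$ to $A$ is an Ahlfors regular self-similar measure of dimension $s$.

\begin{lm}\label{ssmodel}
If $\mu$ is of self-similar type, there is an ergodic model in which $\nu$ is almost surely an affine image of $\mu$. The linear part $L$ of the affine map and its inverse are bounded, and the identity lies in the support of the law of $L$. The dimension of $\mu$ is $E(\{0\})$. If $\mu$ is not supported in an affine hyperplane, then $E(V)>0$ for all $V\ne\Rn$.
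\end{lm}

\begin{proof}
Let $\mu$ be self-similar. Take a two-sided sequence $\mathbf i=(i_j)$ of independent symbols with law $(p_i)$, and an independent Haar distributed element $O$ of the closed group generated by the $O_i$. Consider the map $(\mathbf i,O)\mapsto((i_{j+1})_j,OO_{i_1})$ and its suspension flow under the roof $\log(1/r_{i_1})$, with height coordinate $u$. Let $T$ be the time one map, let $\F_0$ be generated by $u$, $O$ and $i_j$, $j\le1$, and put
$$X=2^uO\lim_{j\to\infty}f_{i_1}\circ\dots\circ f_{i_j}(0).$$
This is a model, and $\nu=(2^uOf_{i_1})_\sharp\mu$. For a product of two measures take the product of two models. Now pass to an ergodic component and replace $X$ by $L_0^{-1}X$, where $L_0$ is in the support of the law of $L$. Since $e_k(\{0\})=H_k(\mu)+O(1)$, the dimension is $E(\{0\})$.

If $E(V)=0$, then $e_k(V)$ is bounded by \eqref{incr}, so $Q_{V\sharp}\nu$ is almost surely purely atomic. By martingale convergence, the largest atom of the conditional law of $Q_VX$ given $\F_k$ has mass tending to 1. By stationarity this mass equals 1. Thus $\nu$ is supported in a translate of $V$.
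\end{proof}

\section{Dimension of projections}\label{proj}

\begin{thm}\label{formula}
For every ergodic model there is a countable family $\mathcal V$ of subspaces of $\Rn$ such that, for every linear map $P$ on $\Rn$,
\begin{equation}\label{mincut}
E(\ker P)=\min_{V\in\mathcal V}\big(\dim P(V)+E(V)\big).
\end{equation}
Consequently there are $m$-dimensional subspaces $V_1,V_2,\dots$ such that
$$E(\ker P)=\min\{m,E(\{0\})\}$$
whenever $P:\Rn\to\R^m$ is injective on every $V_j$.
\end{thm}

\begin{proof}
Call a subspace $N$ \emph{irreducible} if $E(N)<E(N'')+1$ for every $N''\supset N$ with $\dim N''=\dim N+1$. For each irreducible $N$ choose a minimal subspace $F(N)\subset N$ with $E(F(N))=E(N)$. By Lemma \ref{gap} below there is $\epsilon(N)>0$ such that $F(N)\subset N'$ whenever $N'$ is within distance $\epsilon(N)$ of $N$ and $E(N')<E(N)+\epsilon(N)$.

Split the irreducible subspaces into countably many classes $\mathcal S$ of the following kind. All members of $\mathcal S$ have the same dimension and, for some integer $i$, we have $\epsilon(N)>1/i$ on $\mathcal S$, while the diameter of $\mathcal S$ and the oscillation of $E$ on $\mathcal S$ are less than $1/i$. Then $F(N)\subset N'$ for all $N,N'\in\mathcal S$. The intersection $V_{\mathcal S}$ of the members of $\mathcal S$ therefore satisfies $F(N)\subset V_{\mathcal S}\subset N$, and so
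$$E(V_{\mathcal S})=E(N)\qquad\text{for all }N\in\mathcal S.$$
Let $\mathcal V$ consist of the subspaces $V_{\mathcal S}$.

Let $W=\ker P$. For every subspace $V$, \eqref{mono} gives
$$E(W)\le E(V+W)+\dim(V+W)-\dim W\le E(V)+\dim P(V).$$
Conversely, take $N\supset W$ of maximal dimension with $E(W)=E(N)+\dim N-\dim W$. It is irreducible. If $V=V_{\mathcal S}$ belongs to its class, then $E(V)=E(N)$ and $\dim P(V)\le\dim N-\dim W$. This proves \eqref{mincut}.

Finally, for each $V\in\mathcal V$ choose an $m$-dimensional subspace which contains $V$ or is contained in it. If $P$ is injective on these, then
\begin{equation}\label{generic}
\dim P(V)=\min\{m,\dim V\}\qquad\text{for all }V\in\mathcal V.
\end{equation}
Since $\dim V+E(V)\ge E(\{0\})$, the second claim follows.
\end{proof}

\begin{lm}\label{gap}
Let the model be ergodic, let $N$ be irreducible, and let $F\subset N$ be a subspace such that $E(F')>E(F)$ for every hyperplane $F'$ of $F$. Then there is $\epsilon_0>0$ such that $E(N')\ge E(N)+\epsilon_0$ for all $N'$ which are sufficiently close to $N$ and do not contain $F$.
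\end{lm}

\begin{proof}
We may assume $F\ne\{0\}$ and $q=n-\dim N\ge1$. By lower semicontinuity and compactness there is $c>0$ with
\begin{equation}\label{cgap}
E(N'')>E(N)-1+3c,\qquad E(F')>E(F)+3c,
\end{equation}
for all $N''\supset N$ of dimension $\dim N+1$ and all hyperplanes $F'$ of $F$.

Let $Y_1,Y_2,Y_3$ be the components of $X$ in $N^\perp$, $N\cap F^\perp$ and $F$, written in orthonormal coordinates. A subspace $N'$ near $N$ is the kernel of a map $y_1+D_2y_2+D_3y_3$ with small matrices $D_2,D_3$. Here $D_3\neq0$, because $F\not\subset N'$. Define $j$ by $2^{-j}\le\|D_3\|<2^{1-j}$. We shall choose a large $l$, independently of $N'$, and then take $N'$ so close to $N$ that $\|D_2\|\le2^{-l}$ and $j$ is much larger than $l$. The constants $C$ below depend neither on $l$ nor on $N'$.

For $k\ge j$ let $\mathcal C_k^j$ be generated by $\F_0$, $[Y_1]_k$, $[Y_2]_k$ and $[Y_3]_{k-j}$. Let $y_1$ and $y_3$ be the lower corners of $[Y_1]_k$ and $[Y_3]_{k-j}$, and put
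$$S=2^k(Y_1-y_1),\qquad S'=2^kD_3(Y_3-y_3).$$
Let $\sigma$ and $\tau$ be the conditional laws of $S$ and $S'$ given $\mathcal C_k^j$. They are supported in $[-2n,2n]^q$. Given $\mathcal C_k^j$, the vector $2^k(Y_1+D_2Y_2+D_3Y_3)$ is a translate of $S+S'$ up to an error $O(2^{-l})$. Hence \eqref{incr} gives
\begin{equation}\label{step0}
lE(N')\ge H([S+S']_l\mid\mathcal C_k^j)-C.
\end{equation}

We first choose $k$ so that $S$ and $S'$ are nearly independent. The conditional mutual information of $[Y_1]_{k+l}$ and $[Y_3]_{k+l-j}$ given $\mathcal C_k^j$ is
$$I(j,k)=H([Y_1]_{k+l}\mid\mathcal C_k^j)-H([Y_1]_{k+l}\mid\mathcal C_k^{j-l}).$$
The first term lies in $[0,ql]$ and increases with $j$. By a diagonal argument, its Ces\`aro means in $k$ converge along one subsequence for every $j$. The limits $u_j$ increase and are bounded, so $u_j-u_{j-l}\to0$. Thus for every large $j$ there is $k\ge j$ for which $I(j,k)$ is as small as we please in terms of $l$. Given $\mathcal C_k^j$, the two discrete variables take at most $2^{nl}$ pairs of values and determine $S+S'$ within $O(2^{-l})$. By Pinsker's inequality their joint law is on average close to the product law in total variation. For this $k$, \eqref{step0} therefore becomes
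\begin{equation}\label{step1}
lE(N')\ge\Ex H_l(\sigma*\tau)-C.
\end{equation}

Next we show that $\tau$ has large entropy. Let $v\in F$ be a unit singular vector of $D_3$ for its largest singular value. Put $F'=F\cap v^\perp$, $Y_4=v\cdot Y_3$, $Y=(Y_1,Y_2)$ and $k'=k-j$. Given $\mathcal C_k^j$, the cube $[S']_l$ determines $[Y_4]_{k'+l}$ up to boundedly many choices. So
$$\Ex H_l(\tau)\ge H([Y_4]_{k'+l}\mid[Y]_k,\F_{k'})-C.$$
Now $Y$ represents $Q_FX$ and $(Y,Y_4)$ represents $Q_{F'}X$. Splitting at level $k'+l$ and using \eqref{stat}, we get
$$H([Y_4]_{k'+l},[Y]_k\mid\F_{k'})\ge e_l(F')+e_{j-l}(F)-C,\qquad H([Y]_k\mid\F_{k'})\le e_j(F)+C.$$
By \eqref{incr}, \eqref{cgap} and \eqref{conc} it follows that
$$\Ex H_l(\tau)\ge e_l(F')-lE(F)-C\ge2cl$$
for large $l$, uniformly in $v$. As $H_l(\tau)\le2nl$, we obtain
\begin{equation}\label{step2}
\Prob(H_l(\tau)\ge cl)\ge c/(2n).
\end{equation}

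Now consider a random component $\sigma'$ of $\sigma$ of level $i$. It is the magnified conditional law of $Y_1$ given $\mathcal C_k^j$ and $[Y_1]_{k+i}$. These data take boundedly many values given $\F_{k+i}$, so \eqref{conc} applies with $k+i$ in place of $k$. For $\mathcal K=\{N\}$ it shows that $H_r(\sigma')/r\ge E(N)-o(1)$ with probability tending to 1 as $r\to\infty$. On the other hand $\Ex H_r(\sigma')\le rE(N)+C$ by \eqref{incr}. Hence $H_r(\sigma')/r\to E(N)$ in probability. Applied to the set of all $N''$ in \eqref{cgap}, \eqref{conc} shows that, with probability tending to 1,
$$H_r(Q_{e\sharp}\sigma')\ge(E(N)-1+2c)r\qquad\text{for all lines }e\subset N^\perp.$$
So $\sigma'$ is $(c,r)$-unsaturated with probability tending to 1, uniformly in $i$, $j$ and $k$.

Take $\epsilon$ from Lemma \ref{growth}, fix $r$ so large that the last property fails with probability at most $\epsilon c/(4n)$, and take the corresponding $\delta$. By Markov's inequality and \eqref{step2}, the pair $\sigma,\tau$ satisfies the hypotheses of Lemma \ref{growth} with probability at least $c/(4n)$, when $l$ is large. In every case $H_l(\sigma*\tau)\ge H_l(\sigma)-C$, and $\Ex H_l(\sigma)\ge e_l(N)-C$ by \eqref{stat}. Therefore \eqref{step1} yields
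$$lE(N')\ge e_l(N)+c\delta l/(4n)-C.$$
For large $l$ this gives the lemma with $\epsilon_0=c\delta/(8n)$.
\end{proof}

\begin{thm}\label{projthm}
\begin{enumerate}
\item Let $\mu$ be of self-similar type, with dimension $s$. There are $m$-dimensional subspaces $V_1,V_2,\dots$ such that, if $P:\Rn\to\R^m$ is injective on each of them, then $\dim P(A)\ge\min\{s,m\}$ for every Borel set $A$ with $\mu(A)>0$.
\item Let $A\subset\Rn$ be non-empty and bounded. There are $m$-dimensional subspaces $V_1,V_2,\dots$ such that, if $P:\Rn\to\R^m$ is injective on each of them, then $\dim_AP(A)\ge\min\{\dim_AA,m\}$.
\item Let $\omega$ be a finite Borel measure and $P_\lambda$ a Borel family satisfying \eqref{N}. If $A$ satisfies \eqref{ld}, then $\dim_PP_\lambda(A)\ge\min\{s,m\}$ for $\omega$ almost all $\lambda$.
\end{enumerate}
\end{thm}

Under \eqref{N} the conclusions of (1) and (2) hold for $\omega$ almost all $P_\lambda$. If \eqref{N} fails for $V$, then a cube in $V$ violates all three almost everywhere statements.

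\begin{proof}
(1) Apply Theorem \ref{formula} to the model of Lemma \ref{ssmodel}. Let $a<\min\{s,m\}$, and use Lemma \ref{mass} with $\mathcal K=\{\ker P\}$. With positive probability $L(\ker P)\in\mathcal U$. Condition on a typical value of $\F_0$ for which this happens. Then \eqref{ball} exhibits $P_\sharp\mu$ as an increasing limit of measures which give mass $O(2^{-al})$ to balls of radius $2^{-l}$. So $P_\sharp\mu$ vanishes on sets of dimension less than $a$.

For (2) and (3) we build a model as in \cite{F}. By binary expansion, regard measures on $[0,1)^n$ as measures on the space of sequences $(a_1,a_2,\dots)$, $a_k\in\{0,1\}^n$. On the compact set of all probability measures $\sigma$ on this space consider the following Markov chain: draw $a_1$ according to $\sigma$ and pass to the conditional law of $(a_2,a_3,\dots)$. Its transition operator $M$ preserves continuous functions. Hence, given measures $\mu_i$ and integers $K_i\to\infty$, a subsequence of the distributions $K_i^{-1}\sum_{k<K_i}\delta_{\mu_i}M^k$ converges to a stationary distribution $\Theta$. The two-sided stationary chain, with its natural filtration and $X=\sum_{k\ge1}2^{-k}a_k$, is a model. Let $E_\theta$ be the functions $E$ of its ergodic components. Then $E=\int E_\theta\,d\theta$.

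Let $\Phi_{l,W}(\sigma)$ be the entropy of $[Q_W\sum_{k\le l}2^{-k}a_k]_l$. It is continuous in $\sigma$ and equals $H_l(Q_{W\sharp}\sigma)+O(1)$. We have
$$H_{k+l}(Q_{W\sharp}\mu_i)-H_k(Q_{W\sharp}\mu_i)\ge M^k\Phi_{l,W}(\mu_i)-C,$$
with equality up to $O(1)$ for $W=\{0\}$. Average over $k<K_i$, let $i\to\infty$ along the subsequence, and then let $l\to\infty$. We obtain
\begin{equation}\label{lea}
\liminf_i\frac{H_{K_i}(Q_{W\sharp}\mu_i)}{K_i}\ge E(W),\qquad \lim_i\frac{H_{K_i}(\mu_i)}{K_i}=E(\{0\}).
\end{equation}

(2) Let $s=\dim_AA$. Choose $\mu_i$ supported on homothetic copies of finite subsets of $A$, with $H_{K_i}(\mu_i)/K_i\to s$. By \eqref{lea} some ergodic component has $E_\theta(\{0\})\ge s$. Let $P$ be surjective, and let $N_l$ be the largest number of balls of radius $2^{-l}\rho$ needed to cover the part of $P(A)$ in a ball of radius $\rho$, for any $\rho>0$. Then $\Phi_{l,\ker P}\le\log N_l+C$ on all measures reached from the $\mu_i$, and so on the support of $\Theta$. Thus $E_\theta(\ker P)\le\dim_AP(A)$, and Theorem \ref{formula} finishes the proof.

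(3) After a homothety, choose a compact $A_0\subset A\cap[0,1)^n$ of positive measure such that $\mathcal H^s(A\cap B(x,\rho))$ is comparable to $\rho^s$, uniformly for $x\in A_0$ and small $\rho$. Then each dyadic cube of side $2^{-k}$ contains $O(2^{sl})$ dyadic cubes of side $2^{-k-l}$ meeting $A_0$. Let every $\mu_i$ be the normalized restriction $\mu$ of $\mathcal H^s$ to $A_0$. We get $\Phi_{l,\{0\}}\le sl+C$ on the support of $\Theta$, while $E(\{0\})\ge s$ by \eqref{lea}. So $E_\theta(\{0\})=s$ for almost all $\theta$.

Put $\alpha=\min\{s,m\}$. By Theorem \ref{formula}, \eqref{N} and Fubini's theorem, $E(\ker P_\lambda)=\alpha$ for $\omega$ almost all $\lambda$. Fix such a $\lambda$. Let $B\subset\R^m$ be closed, with $b=P_{\lambda\sharp}\mu(B)>0$, and let $N(B,K)$ be the number of dyadic cubes of side $2^{-K}$ meeting $B$. Since $N(P_\lambda(A_0),K)\lesssim2^{\alpha K}$,
$$H_K(P_{\lambda\sharp}\mu)\le b\log N(B,K)+(1-b)\alpha K+C.$$
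By \eqref{lea}, $B$ has upper box dimension at least $\alpha$. Every countable closed cover of $P_\lambda(A)$ contains such a set $B$, which proves (3).
\end{proof}

\begin{rem}
For a self-similar measure without rotations the map $L$ in Lemma \ref{ssmodel} is a scalar. Then $E(W)$ is the dimension of $Q_{W\sharp}\mu$, and \eqref{mincut} says that for \emph{every} linear map $P$,
$$\dim P_\sharp\mu=\min_{V\in\mathcal V}\big(\dim P(V)+\dim Q_{V\sharp}\mu\big).$$
\end{rem}

\begin{rem}\label{short}
The model in the proof of (3) describes $A$ along one sequence of scales only. For Hausdorff dimension all scales must be controlled at once. This would require a rate of convergence in Theorem \ref{formula}, which our argument does not provide.
\end{rem}

\section{Dimension of level sets}\label{levels}

From now on $\Lambda\subset\R^d$ is open, $\lambda\mapsto P_\lambda$ is real analytic, and $\omega$ is Lebesgue measure.

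\begin{thm}\label{level}
Suppose that \eqref{N} holds. Let $\mu$ be of self-similar type, with dimension $s>m$, and let $A=\spt\mu$. Then for almost all $\lambda\in\Lambda$ we have $P_{\lambda\sharp}\mu\ll\mathcal L^m$ and
\begin{equation}\label{l1}
\dim P_\lambda^{-1}\{P_\lambda x\}\cap A\ge s-m\qquad\text{for $\mu$ almost all }x.
\end{equation}
If $\mathcal H^s(A)<\infty$, then equality holds in \eqref{l1}, and for almost all $\lambda$,
\begin{equation}\label{l2}
\mathcal L^m(\{u\in\R^m:\dim P_\lambda^{-1}\{u\}\cap A=s-m\})>0.
\end{equation}
\end{thm}

In particular \eqref{l2} holds for every self-similar set of dimension $s>m$ with the open set condition. If \eqref{N} fails for $V$, then the product of a cube in $V$ with a Cantor set of dimension $1/2$ gives such a set whose projection is null for positively many $\lambda$. So \eqref{N} is necessary also here.

\begin{proof}
The last assertion follows from the others, because almost all level sets of a set of finite $\mathcal H^s$ measure have dimension at most $s-m$; see \cite[Theorem 7.7]{M1}. Restricting to the affine hull of $A$, we may assume that $\mu$ is not supported in a hyperplane. Take the model of Lemma \ref{ssmodel} and its family $\mathcal V$. It is enough to prove the theorem almost everywhere in some neighbourhood of almost every $\lambda_0$.

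We first choose coordinates. For an analytic family $\tilde P_\lambda$ of surjections consider the linear map which takes a row vector $\xi$ to the restrictions of $\xi\,\partial_1\tilde P_\lambda,\dots,\xi\,\partial_d\tilde P_\lambda$ to $\ker\tilde P_\lambda$. Outside a closed null set its rank is locally constant. Its kernel then determines an analytic subbundle of the row space of $\tilde P_\lambda$. We start with $P_\lambda$ and repeat this construction. The subbundle is always proper. Otherwise the row spaces of $P_\lambda$ would contain a fixed non-zero covector for an open set of parameters, and an $m$-plane annihilated by that covector would violate \eqref{N}.

Thus, near almost every $\lambda_0$, we can multiply $P_\lambda$ by an invertible analytic matrix so that the following holds. There are integers $m=m_0>m_1>\dots>m_r=0$ such that, if $P^i_\lambda$ consists of the first $m_i$ rows of $P_\lambda$, then for $i<r$,
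\begin{equation}\label{flag}
\max_{1\le a\le d}\big\|\,\xi\,\partial_aP^i_\lambda|_{\ker P^i_\lambda}\big\|\gtrsim|\xi''|,\qquad\xi=(\xi',\xi'')\in\R^{m_{i+1}}\times\R^{m_i-m_{i+1}}.
\end{equation}

We may also assume that $P_{\lambda_0}$ is surjective and satisfies \eqref{generic}. Then $W=\ker P_{\lambda_0}$ has $E(W)=m$. We claim that $E(W')>m$ for every hyperplane $W'$ of $W$. By \eqref{mincut}, $E(W')=\dim Q_{W'}(V)+E(V)$ for some $V\in\mathcal V$. If $\dim V\le m$, this equals $\dim V+E(V)\ge s$. If $m<\dim V<n$, it is at least $m+E(V)>m$. If $V=\Rn$, it is $m+1$. This proves the claim, and by lower semicontinuity $E(W')>m+c$ for all $W'$, with some $0<c\le1$.

Fix $0<\eta<1$. Apply Lemma \ref{mass} three times: to $\{W\}$ with $a=m-c/12$, to the hyperplanes of $W$ with $a=m+c$, and to the zero subspace with $a=s-\eta$. Let $G_{k,l}$ be the intersection of the three events. Condition from now on on a typical value of $\F_0$ for which $L$ is sufficiently close to the identity. After applying the inverse affine map to $X$ and the $X_k$, the vector $X$ has law $\mu$. By covering with the sets in \eqref{ball} we get, for $\lambda$ in a neighbourhood of a small closed cube $U$ centred at $\lambda_0$ and independent of $\eta$,
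\begin{align}
&\Prob\big(G_{k,l},\ |P^i_\lambda X-y|\le2^{-k-l}\mid\F_k\big)\lesssim2^{-(m_i-c/12)l},\label{A}\\
&\Prob\big(G_{k,l},\ |P^i_\lambda X-y|+|\zeta\cdot X-y'|\le2^{-k-l}\mid\F_k\big)\lesssim2^{-(m_i+c)l},\label{B}
\end{align}
for all $y,y'$ and all unit vectors $\zeta\in\ker P^i_\lambda$. For \eqref{B}, choose a hyperplane of $\ker P_\lambda$ orthogonal to $\zeta$. Then $O(2^{(m-m_i)l})$ sets of the corresponding kind suffice for the covering.

For $\kappa>0$ and $l_0\ge1$ put
$$\Omega'=\bigcap_{l\ge l_0+\kappa k}G_{k,l},\qquad \mu_k(B)=\Prob(\Omega',\ X\in B\mid\F_k).$$
Let $\psi$ be a smooth radial function which equals 1 on the unit ball and vanishes outside the ball of radius 2. Let $\Delta_N$ be the Fourier multiplier $\psi(2^{-N}\xi)-\psi(2^{1-N}\xi)$. Lemma \ref{decay} below provides $C_0,\beta>0$, independent of $\kappa$ and $l_0$, such that
\begin{equation}\label{dec}
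\int_U\Ex\|\Delta_{k+l}P_{\lambda\sharp}\mu_k\|_1\,d\lambda\lesssim2^{-\beta l}\qquad\text{whenever }l\ge C_0(l_0+\kappa(k+l)).
\end{equation}
Take $\kappa\le\eta/(4C_0)$. Then \eqref{dec} holds for all $l\ge\max\{\eta k,2C_0l_0\}$, and for almost all $\lambda\in U$,
\begin{equation}\label{sum}
\sum_{k\ge0}\ \sum_{l>\eta k}\Ex\|\Delta_{k+l}P_{\lambda\sharp}\mu_k\|_1<\infty.
\end{equation}
The terms with $k=0$ show that $P_{\lambda\sharp}\mu_0\ll\mathcal L^m$. Since $\mu_0$ increases to $\mu$ as $l_0\to\infty$, we have $P_{\lambda\sharp}\mu\ll\mathcal L^m$.

By \eqref{sum}, $P_{\lambda\sharp}\mu_k$ has a density $f_k$. It is the sum of a low frequency part, bounded by $M_k=C2^{m(1+\eta)k}$, and a remainder $h_k$ with $\sum_k\Ex\|h_k\|_1<\infty$. Where $f_k>2M_k$ we have $f_k\le2|h_k|$. By the Borel--Cantelli lemma, the event $\Omega''\subset\Omega'$ on which $f_k(P_\lambda X)\le2M_k$ for all $k\ge k_0$ increases to almost all of $\Omega'$ as $k_0\to\infty$.

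Let $\mu''(B)=\Prob(\Omega'',\ X\in B)$, and let $k_0\ge l_0$. For a dyadic cube $D$ of side $2^{-k}$, $k\ge k_0$, and a Borel set $S\subset\R^m$, conditioning on $\F_k$ gives
\begin{align*}
\mu''(D\cap P_\lambda^{-1}(S))&\le2M_k\,\mathcal L^m(S)\,\Prob\big(G_{0,k},\ \operatorname{dist}(X_k,D)\le C2^{-k}\big)\\
&\lesssim2^{-(s-m-(m+1)\eta)k}\mathcal L^m(S).
\end{align*}
Disintegrate $\mu''=\int\mu''_u\,d\mathcal L^mu$ with $\mu''_u$ carried by $P_\lambda^{-1}\{u\}\cap A$. For almost all $u$ the measure $\mu''_u$ then satisfies a Frostman condition with exponent $s-m-(m+1)\eta$. It is non-zero for $P_{\lambda\sharp}\mu''$ almost all $u$. Letting $k_0\to\infty$, $l_0\to\infty$ and $\eta\to0$ along sequences, we obtain \eqref{l1}.
\end{proof}

\begin{lm}\label{decay}
The estimates \eqref{flag}, \eqref{A} and \eqref{B} imply \eqref{dec}.
\end{lm}

\begin{proof}
We prove \eqref{dec} for each $P^i_\lambda$ by downward induction on $i$, with constants $C_i$ and $\beta_i$. The constant $C_i$ is taken so large that all events $G_{k',l'}$ used below contain $\Omega'$. Put
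$$N=k+l,\qquad \gamma=c/(12(m+1)),\qquad \phi=2^{-\gamma l}.$$
Write $\Delta_N=\Delta^{\rm near}+\Delta^{\rm far}$, where the symbol of $\Delta^{\rm near}$ is that of $\Delta_N$ multiplied by $\psi(\xi''/(\phi2^N))$.

We begin with the near part, which vanishes if $m_{i+1}=0$. On the support of its symbol $|\xi'|$ is comparable to $2^N$. So $\Delta^{\rm near}$ is the composition of $\Delta_N$, the operator $\Delta'=\sum_{|b|\le2}\Delta_{N+b}$ acting in the first $m_{i+1}$ variables, and convolution in the other variables with a kernel $K$ satisfying $\|K\|_1\lesssim1$ and $\|\nabla K\|_1\lesssim\phi2^N$. Let $k'=N-\lfloor\gamma l/2\rfloor$. Then $\mu_k=\Ex(\mu_{k'}\mid\F_k)$, and $\mu_{k'}$ is supported in a ball of radius $C2^{-k'}$. Freezing the last coordinates on this ball, we get
$$\|\Delta^{\rm near}P^i_{\lambda\sharp}\mu_{k'}\|_1\lesssim\|\Delta'P^{i+1}_{\lambda\sharp}\mu_{k'}\|_1+\phi2^{N-k'}.$$
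The last term is at most $2^{-\gamma l/2}$, and the induction hypothesis applies to the first.

For the far part write $P_\lambda=P^i_\lambda$. Condition on $\F_k$, subtract $X_k$ and magnify by $2^k$. This does not change the $L^1$ norms, and the frequency becomes $R=2^l$. Let $p=\lfloor l/3\rfloor$ and $\rho=2^{-p}$. Now $\mu_k$ is the expectation of a random measure $\sigma$, the magnified $\mu_{k+p}$. This has mass at most 1 and is supported in a ball $B(z,C\rho)$ with $|z|\le C$, where $z$ is the magnified $X_{k+p}$. It vanishes outside the event $G=G_{k,p'}$, $p'=\lfloor p-\gamma l\rfloor$. By \eqref{A}, with $k+p$ and $l-p$, the measure $P_{\lambda\sharp}\sigma$ gives mass $O((R\rho)^{-m_i+c/12})$ to balls of radius $1/R$. Hence
\begin{equation}\label{piece}
\|\Delta^{\rm far}P_{\lambda\sharp}\sigma\|_2^2\le\|\Delta_lP_{\lambda\sharp}\sigma\|_2^2\lesssim\rho^{-m_i}R^{c/12}.
\end{equation}

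Cover $U$ by disjoint cubes $I$ of side $\rho$. Fix one of them, with centre $\lambda_I$, and a smooth bump $\chi\ge\chi_I$ adapted to $2I$. For the $O(\rho^{-m_i})$ relevant dyadic cubes $B\subset\R^{m_i}$ of side $\rho$, let $\Omega_B=G\cap\{P_{\lambda_I}z\in B\}$ and
$$g_{B,\lambda}=\Ex\big(\chi_{\Omega_B}\,\Delta^{\rm far}P_{\lambda\sharp}\sigma\big).$$
The kernel of $\Delta^{\rm far}$ decays rapidly beyond the distance $1/(\phi R)$, which is at most $R^{-1/2}\rho$. So for $\lambda\in I$,
\begin{equation}\label{L1L2}
\|g_{B,\lambda}\|_1\lesssim\rho^{m_i/2}\|g_{B,\lambda}\|_2+\mathrm{Err}.
\end{equation}
Here and below $\mathrm{Err}$ is smaller than any power of $1/R$.

Fix $\xi$ in the support of the far symbol. Choose $a$ by \eqref{flag}, at $\lambda_I$, and write $\xi\,\partial_aP_{\lambda_I}$ as the sum of a vector of length $O(R)$ in the row space of $P_{\lambda_I}$ and a vector $b\zeta$. Here $\zeta\in\ker P_{\lambda_I}$ is a unit vector and $b\gtrsim\phi R$. We expand $\int\chi(\lambda)|\widehat{g_{B,\lambda}}(\xi)|^2\,d\lambda$ using two independent copies $(\sigma,z)$ and $(\sigma',z')$. This produces the integrals
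$$\int\chi(\lambda)\,e^{-2\pi i\,\xi\cdot P_\lambda(x-x')}\,d\lambda,\qquad x\in\spt\sigma,\ x'\in\spt\sigma'.$$
On $2I$ the derivative of $\xi\cdot P_\lambda(x-x')$ in $\lambda_a$ is $\xi\,\partial_aP_{\lambda_I}(z-z')+O(R\rho)$, and the higher derivatives are $O(R)$. Since $R\rho^2\ge R^{1/3}$, integration by parts shows that the integral is $\mathrm{Err}$ unless $|\xi\,\partial_aP_{\lambda_I}(z-z')|\lesssim R\rho$. As also $|P_{\lambda_I}(z-z')|\lesssim\rho$, the remaining pairs satisfy $|\zeta\cdot(z-z')|\lesssim\rho/\phi$.

By \eqref{B}, with $k$ and $p'$, for each $z$ the probability that the second copy lies in $\Omega_B$ and satisfies this relation is $O((\rho/\phi)^{m_i+c})$. The relation is symmetric. So we may use $2|\widehat\sigma\,\widehat{\sigma'}|\le|\widehat\sigma|^2+|\widehat{\sigma'}|^2$ for these pairs and then integrate in $\xi$, which gives
$$\int_I\|g_{B,\lambda}\|_2^2\,d\lambda\lesssim(\rho/\phi)^{m_i+c}\int\chi(\lambda)\,\Ex\big(\chi_{\Omega_B}\|\Delta^{\rm far}P_{\lambda\sharp}\sigma\|_2^2\big)\,d\lambda+\mathrm{Err}.$$
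Summing over $B$ and using \eqref{piece},
$$\sum_B\int_I\|g_{B,\lambda}\|_2^2\,d\lambda\lesssim\mathcal L^d(I)\,\rho^c\phi^{-m-1}R^{c/12}\lesssim\mathcal L^d(I)\,R^{-c/6}.$$
By \eqref{L1L2} and the Cauchy--Schwarz inequality in $B$ and $\lambda$,
$$\int_I\Big\|\sum_Bg_{B,\lambda}\Big\|_1\,d\lambda\lesssim\mathcal L^d(I)\,R^{-c/12}.$$
Summation over $I$ bounds the far part by $O(2^{-cl/12})$, and the induction is complete.
\end{proof}

\section{Intersections}\label{inters}

Let $g_\lambda$, $\lambda\in\Lambda$, be a real analytic family of invertible linear maps of $\Rn$. As in \cite{M2}, we view intersections as level sets of
$$P_\lambda:\R^{2n}\to\Rn,\qquad P_\lambda(x,y)=x-g_\lambda(y).$$

\begin{thm}\label{inter}
Suppose that these maps $P_\lambda$ satisfy \eqref{N}. Let $A,B\subset\Rn$ be self-similar sets with the open set condition, of dimensions $s$ and $t$ with $s+t>n$. Then for almost all $\lambda$,
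$$\dim A\cap(g_\lambda(B-y)+x)=s+t-n\qquad\text{for $\mathcal H^s\times\mathcal H^t$ almost all }(x,y)\in A\times B,$$
and
$$\mathcal L^n(\{z\in\Rn:\dim A\cap(g_\lambda(B)+z)=s+t-n\})>0.$$
\end{thm}

\begin{proof}
The product of the normalized Hausdorff measures on $A$ and $B$ is of self-similar type. It is Ahlfors regular of dimension $s+t$, so $\mathcal H^{s+t}(A\times B)<\infty$ and Theorem \ref{level} applies. The map $(x,y)\mapsto x$ is bi-Lipschitz from $P_\lambda^{-1}\{z\}\cap(A\times B)$ onto $A\cap(g_\lambda(B)+z)$.
\end{proof}

The determinant of $P_\lambda$ on a fixed subspace is a non-trivial linear combination of the maximal minors of $P_\lambda$. So \eqref{N} holds on a connected parameter set whenever these minors are linearly independent functions of $\lambda$. This is so if $P_\lambda=(I,M_\lambda)$, $\lambda\in\R$, and the entries of $M_\lambda$ are the distinct powers $\lambda^{2},\lambda^{4},\lambda^{8},\dots$, since different minors then involve different monomials. Hence \eqref{N} holds for generic polynomial curves of sufficiently high degree, for all $n$ and $m$, both in Theorem \ref{level} and in Theorem \ref{inter}. For the orthogonal group it fails, on the graph of a fixed orthogonal map. Theorem \ref{inter} therefore does not contain the results on rotations in \cite{M2} and \cite{PST}.

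In Theorem \ref{inter} it is not enough to test the family on pairs of subspaces. Let $g$ range over the reflections of $\R^3$ in planes through the origin. Any two subspaces $V,W$ are in general position after almost every such $g$ is applied to $W$. Let $K\subset[0,1]$ consist of the numbers with digits $0,\dots,99$ in base $5000$, and let $A=B=K^3$. Then $\dim A+\dim B>3.2$, while $\dim(A-A)\le3\log199/\log5000<2$. As $I-g$ has rank one, $A-g(B)$ is contained in the sum of $A-A$ and a segment. So for every reflection $g$ the sets $A$ and $g(B)+z$ are disjoint for almost all $z$.

\end{document}
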